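\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
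\newcommand{\Det}{\det\nolimits'}

\begin{document}

\title{Analytic torsion in regular towers of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider closed hyperbolic manifolds of dimension $2m+1\geq 3$ that are commensurable with an orbifold containing a mirror, such as arithmetic manifolds of simplest type. We show that each of them has a finite cover with a cofinal tower of finite regular covers along which the determinant of the Laplacian on $m$-forms is exponentially smaller than its $L^2$-analogue predicts. In dimension three, the logarithm of Ray--Singer torsion per unit volume then stays below $1/6\pi$ by a definite amount. This disproves the approximation conjectures for analytic torsion of L\"uck and of Brock--Dunfield. In every odd dimension, approximation of analytic torsion fails along a tower of regular covers of infinite degree. The obstruction is the equivariant Euler characteristic of a reflection.
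\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Background}

Let $M$ be a closed, oriented Riemannian manifold, and $N\to M$ a regular cover. Let $\Tr_e$ be the von Neumann trace of the deck group, $\Delta^p$ the Laplacian on $p$-forms on $N$, and $P^p$ the projection onto its $L^2$-kernel. With $\vartheta_p(t):=\Tr_e(e^{-t\Delta^p}-P^p)/\vol(M)$, we set
\begin{equation}\label{eq ell}
\begin{split}
\ell_p(N)&:=-\left.\frac{d}{ds}\right|_{s=0}\frac{1}{\Gamma(s)}\int_0^1t^{s-1}\vartheta_p(t)\,dt-\int_1^\infty t^{-1}\vartheta_p(t)\,dt,\\
\tau(N)&:=\frac12\sum_p(-1)^p\,p\,\ell_p(N).
\end{split}
\end{equation}
The second integral converges if the deck group is residually finite \cite{Schick}. For a finite cover, $\ell_p(N)\vol(N)$ is the logarithm of the regularised determinant of $\Delta^p$, and $\tau(N)\vol(N)$ is the logarithm of the Ray--Singer torsion $T(N)$. For an infinite cover, $\tau(N)$ is the $L^2$-analytic torsion of Lott and Mathai \cite{Lott,Mathai} per unit volume. It corresponds to the identity element in the theory of equivariant analytic torsion of Hochs and Saratchandran \cite{HS}. For example, $\tau(\bH^3)=1/6\pi$. As is stressed in \cite{HS}, the difficulty with these invariants lies in the integral over large times.

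A \emph{cofinal regular tower} is a sequence of covers $M_i=\tilde M/\Pi_i$, for decreasing normal subgroups $\Pi_i<\pi_1(M)$ with trivial intersection. Along such a tower of finite covers, normalised Betti numbers converge to $L^2$-Betti numbers \cite{Lueck94}. L\"uck conjectured that also
\begin{equation}\label{eq conj}
\lim_{i\to\infty}\tau(M_i)=\tau(\tilde M),
\end{equation}
see conjecture 8.2 in \cite{Lueck16}. Bergeron and Venkatesh \cite{BV} proved the analogue for strongly acyclic coefficients, where the Laplacians have a uniform spectral gap. For trivial coefficients, \eqref{eq conj} is the analytic half of their conjecture on torsion in the homology of congruence subgroups. Brock and Dunfield found hyperbolic $3$-manifolds that converge locally to $\bH^3$ while $\tau$ tends to zero. These do not cover a common manifold, and they conjectured that $\tau$ tends to $1/6\pi$ for covers of any fixed closed hyperbolic $3$-manifold, see conjecture 1.13 in \cite{BD}.

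Kammeyer \cite{Kammeyer} recently disproved the algebraic form of \eqref{eq conj}, the determinant approximation conjecture, for the Heisenberg group. He notes that this leaves aspherical manifolds unaffected, and asks what happens for lattices in semisimple Lie groups. Guo \cite{Guo} found cofinal towers of cusped hyperbolic $3$-manifolds without homology torsion. Homology torsion differs from analytic torsion by a regulator, which is not expected to be small in general \cite{BD}.

Our goal is to show that \eqref{eq conj} fails for hyperbolic manifolds, and that one reflection suffices to make it fail.

\subsection*{The Euler characteristic of a reflection}

The $g$-Euler characteristic of \cite{HS} vanishes in odd dimensions if $g$ preserves the orientation. For a reflection $r$, the fixed set has even dimension, and this is no longer so. Concretely, a mirror $Y$ of an orbifold contributes
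\begin{equation}\label{eq index}
\tfrac12\chi(Y)\tr U(r)
\end{equation}
to the Euler characteristic with coefficients in a representation $U$. This is the basis of Lefschetz number methods for producing cohomology \cite{Rohlfs}. We use it to produce small nonzero eigenvalues, as follows.

Take a long cyclic cover, and twist $U$ by a sign on each mirror. For random signs, the contributions \eqref{eq index} have a surplus in one half of the cover and a deficit in the other half. If the twisted complex is nevertheless acyclic, then its differential has to pair the surplus with the deficit, over a long distance. Conjugating by a slowly varying exponential weight, as in \cite{CT}, we show that this makes the determinant exponentially smaller.

The main work is the proof of acyclicity, theorem \ref{thm vanishing}. There we twist further by representations in which all reflections act trivially, and cut along totally geodesic walls. A cohomology class gives rise to a subspace of the harmonic forms on each wall, in the spirit of Friedman's maximum excess of a sheaf on a graph \cite{Friedman}. We exclude these subspaces by a spectral gap, as in the construction of dimension expanders in \cite{LZ}.

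\subsection*{Summary of main results}

Let $m\geq1$ and $\bH:=\bH^{2m+1}$. Let $M$ be a closed hyperbolic manifold of dimension $2m+1$. We assume that $\pi_1(M)$ is commensurable with a lattice of isometries of $\bH$ that contains a reflection. Examples are all closed arithmetic manifolds of simplest type, all doubles of compact hyperbolic manifolds with totally geodesic boundary, and all manifolds commensurable with a compact Coxeter orbifold.

\begin{mainthm}\label{thm A}
There are an oriented finite cover $M'$ of $M$, and a cofinal regular tower of finite covers $M_i\to M'$, such that
\[
\limsup_{i\to\infty}\ell_m(M_i)<\ell_m(\bH).
\]
\end{mainthm}

\begin{mainthm}\label{thm B}
\begin{itemize}
\item[(a)] If $M$ has dimension three, then the tower in theorem \ref{thm A} satisfies
\[
\limsup_{i\to\infty}\frac{\log T(M_i)}{\vol(M_i)}<\frac1{6\pi}.
\]
\item[(b)] In every odd dimension, $M'$ has a cofinal regular tower of covers $N_i$, with infinite, residually finite deck groups, such that
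\[
\limsup_{i\to\infty}\,(-1)^{m+1}\tau(N_i)<(-1)^{m+1}\tau(\bH).
\]
\end{itemize}
\end{mainthm}

Part (a) disproves the conjectures of L\"uck and of Brock--Dunfield, also for arithmetic manifolds. The combinatorial version, proposition \ref{prop loss}, shows that determinant approximation fails for cocompact lattices in $\SO_0(2m+1,1)$, for all $m\geq1$.

\subsection*{Open questions}

In dimensions five and higher, we do not prove that \eqref{eq conj} fails for finite covers. We cannot exclude that the defect in theorem \ref{thm A} is cancelled by defects in other degrees. Our towers are built from deformations of the lattice, and say nothing about the conjecture of \cite{BV} for congruence towers. We also do not know whether \eqref{eq conj} can fail for a hyperbolic manifold without any reflection in its commensurability class.

\section{Twisted determinants}\label{sec twist}

Let $\Gamma_0$ be a lattice as in the introduction. Passing to a subgroup, we assume that $\Gamma_0=\Pi_0\rtimes\langle r\rangle$, where $r$ is a reflection and $\Pi_0<\pi_1(M)$ preserves the orientation. Fix a smooth $\Gamma_0$-invariant triangulation of $\bH$, such that the stabiliser of a simplex fixes it pointwise. Let $d$ be the coboundary on $\ell^2$-cochains, $d_p$ its restriction to degree $p$, and $D:=d+d^*$. We write $\Box^p$ for $D^2$ in degree $p$.

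In this section, $\Gamma<\Gamma_0$ is any subgroup of finite index. Its von Neumann trace is $\Tr_\Gamma$, with associated norms $\|\cdot\|_q$. We write $\det$ for the Fuglede--Kadison determinant, and $\Det$ for the version that ignores the kernel. See \cite{Lueck02} for these notions.

Let $Q_\lambda$ and $P_\lambda$ be the spectral projections of $\Delta$ and $D^2$ for $[0,\lambda^2]$. There is a $g_0>0$ such that, as $\lambda\to0$,
\begin{equation}\label{eq spectrum}
\Tr_\Gamma Q_\lambda=O(\lambda),\quad \Tr_\Gamma P_\lambda=O(\lambda),\quad \Delta^p,\Box^p\geq4g_0\ \text{ for }p\neq m,m+1.
\end{equation}
For forms this is the Plancherel formula, see section VII of \cite{Lott}. It carries over to cochains by theorem 2.68 in \cite{Lueck02}.

We give forms the Sobolev norm $\|(1+\Delta)^{m+1}\omega\|_{L^2}$. Integration over simplices $\cI$, and the Whitney map $\cW$ of a smooth invariant partition of unity, are then bounded, local, equivariant chain maps with $\cI\cW=1$ \cite{Dodziuk}.

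\subsection{Cup products on the low spectrum}

Let $\phi\colon\Gamma\to\Z$ be a homomorphism, and $X$ a function on simplices with $X(\gamma c)=X(c)+\phi(\gamma)$. Let $X'$ be a smooth function on $\bH$ with the same transformation law. We write $\alpha:=dX'$, and use the same letter for exterior multiplication by this invariant form.

\begin{lemma}\label{lem forms}
We have $\|Q_\lambda\alpha Q_\lambda\|_2^2=o(\lambda)$ as $\lambda\to0$.
\end{lemma}
\begin{proof}
The norm of the Schwartz kernel of $Q_\lambda$ at $(y,z)$ is a function $k(s)$ of $s=\dist(y,z)$. By \eqref{eq spectrum}, both $\sup k$ and $\int_{\bH}k(s)^2\,dz$ are $O(\lambda)$. Now
\[
\|Q_\lambda\alpha Q_\lambda\|_2^2=\int_{\Gamma\backslash\bH}\int_{\bH}b_{y,z}(\alpha_y,\alpha_z)\,dz\,dy,
\]
for an isometry-invariant family of bilinear forms $b_{y,z}$ of norm at most $k(s)^2$. The components of $\alpha$ are functions of mean zero on the oriented frame bundle. In polar coordinates, the integral for fixed $s$ is a combination of their correlations under the time $s$ frame flow, with coefficients $O(k(s)^2)$. These correlations tend to zero as $s\to\infty$ \cite{HM}. So for all $\eta>0$ there is an $R$ such that the region $s\geq R$ contributes at most $\eta\lambda$. The region $s\leq R$ contributes $O(\lambda^2)$.
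\end{proof}

\begin{lemma}\label{lem cochains}
We have $\|P_\lambda[d,X]P_\lambda\|_2^2=o(\lambda)$ as $\lambda\to0$.
\end{lemma}
\begin{proof}
The operator $E:=\cI X'\cW-X$ is local and equivariant, hence bounded, and $[d,X]=\cI\alpha\cW-[d,E]$. The operator $P_\lambda[d,E]P_\lambda$ has norm $O(\lambda)$.

Fix $n\geq1$, and write $Q:=Q_{n\lambda}$ and $J:=d^*\Delta^{-1}(1-Q)$. Then $1-Q=dJ+Jd$ and $\|J\|\leq1/n\lambda$. Let $u$ be a unit vector in the image of $P_\lambda$. The forms $\omega:=\cW u$ and $\omega':=\alpha Q\omega$ have norm $O(1)$, and their differentials have norm $O(\lambda)$. Since $\|P_\lambda d\|\leq\lambda$, both
\begin{align*}
P_\lambda\cI\alpha(1-Q)\omega&=-P_\lambda d\,\cI\alpha J\omega+P_\lambda\cI\alpha Jd\omega\quad\text{and}\\
P_\lambda\cI(1-Q)\omega'&=P_\lambda d\,\cI J\omega'+P_\lambda\cI Jd\omega'
\end{align*}
are $O(1/n)$. Hence, with $C$ independent of $n$,
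\[
\|P_\lambda[d,X]P_\lambda\|_2\leq C\|Q\alpha Q\|_2+C(\lambda+1/n)\lambda^{1/2}.
\]
Apply lemma \ref{lem forms}, and then let $n\to\infty$.
\end{proof}

\subsection{Small twists}

For $x\in\R$, the operator $d_x:=e^{-xX}de^{xX}$ is bounded and equivariant. Let $D_x:=d_x+d_x^*$. We set $t(x):=\log\Det d_{m,x}$ if $D_x$ is injective, and $t(x):=-\infty$ otherwise. By \eqref{eq spectrum}, $t(0)$ is finite.

\begin{proposition}\label{prop corner}
We have $t(x)+t(-x)\leq2t(0)+o(x)$ as $x\downarrow0$.
\end{proposition}
\begin{proof}
For small $x$, the operators $D_x^2$ are invertible in degrees other than $m$ and $m+1$. The logarithms of their determinants are smooth in $x$, and each $\log\Det d_{p,x}$ with $p\neq m$ is a linear combination of them. Also,
\[
t(x)=\tfrac12\log\det|D_x|-\sum_{p\neq m}\log\Det d_{p,x}.
\]
So it is enough to prove the claim for $\log\det|D_x|$.

Write $D_x=D+xV+x^2R_x$, with $V=[d,X]+[d,X]^*$ and $R_x$ uniformly bounded. Fix $\eta>0$, and set $\varepsilon:=\eta x$ and $F:=\max(|D|,\varepsilon)$. By \eqref{eq spectrum},
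\[
\log\det F\leq\log\det|D|+C\varepsilon,\quad\Tr_\Gamma F^{-1}=O(|\log\varepsilon|),\quad\Tr_\Gamma F^{-2}=O(1/\varepsilon).
\]
Decompose $F^{-1/2}D_xF^{-1/2}=B_0+B_1+B_2$ according to the three terms of $D_x$. Then $\|B_0\|\leq1$, and $\|B_2\|_1$ and $\|B_2\|_2^2$ are $o(x)$. From $F^{-1}=\int_\varepsilon^\infty P_\lambda\lambda^{-2}\,d\lambda$ we obtain
\[
\|B_1\|_2^2=\frac{x^2}{\varepsilon}\int_1^\infty\!\!\int_1^\infty\varepsilon^{-1}\|P_{\varepsilon s}VP_{\varepsilon s'}\|_2^2\,\frac{ds\,ds'}{s^2s'^2}.
\]
The function $\varepsilon^{-1}\|P_{\varepsilon s}VP_{\varepsilon s'}\|_2^2$ is at most $C\min(s,s')$, and tends to zero pointwise by lemma \ref{lem cochains}. So $\|B_1\|_2^2=o(x)$ by dominated convergence. The inequality $\log\det|B|\leq\frac12\Tr_\Gamma(B^2-1)$, for self-adjoint $B$, now gives
\[
\log\det|D_x|\leq\log\det|D|+C\eta x+\Tr_\Gamma(B_0B_1)+o(x).
\]
For $D_{-x}$, the same holds with the opposite sign of $\Tr_\Gamma(B_0B_1)$. Add the two inequalities, and let $\eta\to0$.
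\end{proof}

\section{Harmonic forms on walls}\label{sec walls}

A \emph{tile} is a convex set $\cA\subset\bH$ bounded by infinitely many disjoint hyperplanes, its \emph{walls}, together with a torsion-free discrete group $G$ of orientation-preserving isometries that acts cocompactly on it. Let $I$ be the set of boundary components of $A:=\cA/G$. We call an orbit of walls a \emph{class}, so classes correspond to elements of $I$.

\subsection{The scattering operator}

A wall $W$ cuts off an open disc $D_W$ in the sphere at infinity $S^{2m}$. The complement of these discs is the limit set of $G$. It is porous, because all points of $\cA$ lie within a fixed distance of a wall. In particular, it has measure zero.

The reduced $L^2$-cohomology of $W$ is its space $\cH_W$ of harmonic $L^2$-forms of degree $m$. The normal projection $\pi_W\colon D_W\to W$ is conformal. It identifies $\cH_W$ isometrically with the closed and coclosed $L^2$-forms of degree $m$ on $D_W$. We view $\cH:=\bigoplus_W\cH_W$ as a space of forms on $S^{2m}$. For $e\in I$, let $E_e$ be the projection of $\cH$ onto the sum over the class $e$. Its trace is $b_e:=\Tr_GE_e=(-1)^m\chi(e)>0$.

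Let $S$ be the operator on $L^2$-forms of degree $m$ on $S^{2m}$ that is $1$ on closed forms and $-1$ on coclosed forms. It is unitary and conformally invariant. For $m=1$, it is the Beurling transform.

\begin{lemma}\label{lem S}
Let $r_W$ be the reflection in $W$. Then $S\omega=r_W^*\omega$ for all $\omega\in\cH_W$. Hence $S$ preserves $\cH$, and its diagonal blocks $\cH_W\to\cH_W$ vanish.
\end{lemma}
\begin{proof}
Using dilations of $D_W$, we may assume that $\omega$ is smooth up to the boundary. The tangential part of $\omega+r_W^*\omega$ is continuous across $\partial D_W$, so this form is closed. The same argument for $\star\omega$ shows that $\omega-r_W^*\omega$ is coclosed.
\end{proof}

From now on we restrict $S$ to $\cH$, and write $\cL:=\ker(S-1)$.

\begin{lemma}\label{lem tile cohomology}
The reduced $L^2$-cohomology of $\cA$ vanishes outside degree $m$. In degree $m$, restriction to the walls maps it injectively onto a dense subspace of $\cL$.
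\end{lemma}
\begin{proof}
The double of $A$ is $L^2$-acyclic. By the Mayer--Vietoris sequence, restriction is injective, and the $L^2$-Betti numbers of $A$ are half those of $\partial A$. By lemma \ref{lem S}, $\dim_G\cL=\frac12\dim_G\cH$. So we only need to show that the image lies in $\cL$.

Represent a class by a closed Whitney form $\omega$, and let $\omega_W$ be the harmonic part of $\omega|_W$. Let $\eta$ be a smooth $(m-1)$-form on the closed Poincar\'e ball. The hyperbolic norm of $d\eta$ at $y$ is $O(e^{-m\dist(0,y)})$. This is square-integrable on $\cA$ and $\partial\cA$, since $G$ has a nonempty domain of discontinuity. So $\sum_W\int_W\omega_W\wedge d\eta=0$ by Stokes' theorem. The forms $\pi_W^*\eta$ and $\eta$ have the same tangential part on $\partial D_W$. Therefore also $\sum_W\int_{D_W}\omega_W\wedge d\eta=0$. This says that $(\omega_W)_W$ is closed on $S^{2m}$.
\end{proof}

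\subsection{Choosing a tile}

\begin{lemma}\label{lem choice}
For all $R>0$, there is a tile $\cA$ with $G<\Gamma_0$ such that
\begin{enumerate}
\item the walls are mirrors of $\Gamma_0$, at distance at least $R$ from each other;
\item some mirror of $\Gamma_0$ projects to a closed, embedded, two-sided hypersurface in the interior of $A$;
\item $\|E_eSE_f\|\leq1/8$ for all $e,f\in I$.
\end{enumerate}
\end{lemma}
\begin{proof}
The product of two reflections in $\Gamma_0$ lies in $\Pi_0$. So distinct mirrors are disjoint, and their distance is half the translation length of this product. Colour the regions between the mirrors alternately with two colours. Let $\Pi''<\Pi'<\Pi_0$ be normal subgroups of finite index in $\Gamma_0$ that preserve the colours, with systoles at least $2R''$ and $2R'$, respectively. If $R'\geq R$ is large, then some region $\cA$ between the mirrors of $\Pi'\langle r\rangle$ has a mirror of $\Gamma_0$ in its interior. Let $G$ be its stabiliser in $\Pi''$. Then (1) and (2) hold, and distinct walls in one class have distance at least $R''$.

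For (3), we use the upper half-space model, with $\infty$ in the limit set. Then $S$ is a matrix of second order Riesz transforms on $\R^{2m}$, so its kernel off the diagonal is $O(|y-z|^{-2m})$. For $y\in D_W$, let $\delta(y)$ be the distance to $\partial D_W$. The point $\hat y:=(y,\delta(y))\in\bH$ lies within distance $1$ of $W$. For $y$ and $z$ in distinct discs, we have $|y-z|\geq\delta(y)+\delta(z)$, and
\[
q(y,z):=\delta(y)\delta(z)|y-z|^{-2}
\]
is comparable to $e^{-\dist(\hat y,\hat z)}$.

Let $\Omega$ be a union of discs, and suppose that $\int_{\Omega\cap B(y,\varrho)}\delta^{-3a}\leq C\varrho^{2m-3a}$ whenever $\varrho\geq\delta(y)$. For a single disc not containing $y$, this holds with $a=1/4$ and $C$ depending only on $m$. For the union of all discs, it holds by porosity, with $a>0$ and $C$ depending on $\cA$. Multiplying the integrand by $(\varepsilon/q)^a$ and summing over dyadic annuli, we find that
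\[
\int_{\{z\in\Omega\setminus D_W;\ q(y,z)\leq\varepsilon\}}|y-z|^{-2m}\delta(z)^{-2a}\,dz\leq C'\varepsilon^a\delta(y)^{-2a}.
\]
By the Schur test, the part of $E_eSE_f$ where $q\leq\varepsilon$ has norm at most $1/16$, for an $\varepsilon$ that depends only on $\cA$.

Now take $R''$ so large that for each $y$, the points $z$ in a given class with $q(y,z)>\varepsilon$ lie in one disc. We always have $q=O(e^{-R'})$. So the estimate for a single disc bounds the norm of the remaining part by $Ce^{-R'/4}$, with $C$ depending only on $m$. This is at most $1/16$ if $R'$ was chosen large enough.
\end{proof}

\subsection{Operators that almost commute with $S$}

Fix a finite set $\Sigma\subset G$ and $\kappa>0$. A finite-dimensional unitary representation $U$ of $G$ is \emph{expanding} if
\[
\|\xi\|_{\HS}\leq\kappa\sum_{g\in\Sigma}\|U(g)\xi U(g)^{-1}-\xi\|_{\HS}
\]
for all traceless $\xi\in\End(U)$. We let $G$ act diagonally on $\cH\otimes U$.

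\begin{proposition}\label{prop gap}
There is a $C>0$ such that for all expanding $U$, and all bounded, self-adjoint, $G$-equivariant operators $X=\bigoplus_WX_W$ on $\cH\otimes U$ with $\Tr_GX=0$,
\[
\|X\|_2\leq C\|[S,X]\|_2.
\]
\end{proposition}
\begin{proof}
\emph{Step 1: the blocks of $S$.} Let $s\colon\cH_W\to\cH_{W'}$ be a block of $S$, with $W'\neq W$. Up to a unitary, it is restriction to the relatively compact ball $\beta:=r_W(D_{W'})$ in $D_W$. Identify $D_W$ with the unit ball so that $\beta$ is centred at $0$, with radius $\varrho<1$. Then $s^*s$ acts as $\varrho^{2m+2j}$ on forms whose coefficients are homogeneous of degree $j$. Its top eigenspace consists of the constant forms. These span the reproducing kernels of $\cH_W$ at the hyperbolic centre of $\beta$.

We view $X_W$ as a kernel on $W\times W$ with values in $\End(U)$. It is harmonic in both variables. By the mean value inequality and cocompactness,
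\begin{equation}\label{eq kernel}
\sup_z\int_W|X_W(y,z)|^2\,dy\leq C\|X\|_2^2.
\end{equation}
The group $G$ acts freely on pairs $(W,W')$. Summing over the orbits, we have
\[
\|X\|_2^2=\sum\|sX_W\|_{\HS}^2,\qquad\|[S,X]\|_2^2=\sum\|sX_W-X_{W'}s\|_{\HS}^2.
\]
By \eqref{eq kernel}, a term in the first sum is at most $C\vol(\beta)\|X\|_2^2$. These hyperbolic volumes add up to $\vol(\partial A)$. So a fixed finite set of pairs accounts for half of $\|X\|_2^2$.

\emph{Step 2: scalar solutions.} Let $(Y_W)_W$ be kernels for $U=\C$ that are harmonic and uniformly square-integrable in each variable, but need not be equivariant. Suppose that $sY_W=Y_{W'}s$ for all pairs. We claim that $Y$ is a multiple of the identity.

The kernel $Y_W$ commutes with every $s^*s$. So it preserves the span of the reproducing kernels at $z$ whenever $z$ is the centre of a ball $\beta$. This condition on $z$ defines a closed real analytic subset of $D_W$. The centres accumulate at every point of every sphere $\partial\beta$, and a suitable compact set contains infinitely many of these disjoint spheres. The complement of a proper analytic set has locally finitely many components, so the condition holds for all $z$.

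The same applies to $Y_W^*$. Hence $Y_W(y,z)=k(y,z)\psi(z)=\psi(y)k(y,z)$, where $k$ is the reproducing kernel and $\psi$ is a bundle endomorphism. Evaluating at $z=0$ shows that $k(y,z)$ is a positive multiple of geodesic parallel transport. So $\psi$ is parallel, which means that $\psi=\lambda_W+\mu_W\star$. As $s$ is injective and anticommutes with $\star$, we get $\lambda_W=\lambda_{W'}$ and $\mu_W=-\mu_{W'}$. There are more than two walls, so the claim follows.

\emph{Step 3: compactness.} Suppose that the proposition is false. Then there are $U_n$ and $X_n$ with $\|X_n\|_2=1$ and $\|[S,X_n]\|_2\to0$. By step 1, we may assume that $\|sX_{n,W}\|_{\HS}\geq c>0$ for a fixed pair.

The operator $(ss^*)^{1/4}$ is, up to a unitary, restriction to a relatively compact ball in $D_{W'}$. So $X_{n,W'}(ss^*)^{1/4}$ has bounded Hilbert--Schmidt norm by \eqref{eq kernel}. Therefore $X_{n,W'}s$ has Hilbert--Schmidt norm $O(\varrho^{j/2})$ on forms of homogeneity greater than $j$. Up to an error $o(1)$, the same holds for $sX_{n,W}$. Since $s$ is compact, we find polynomial forms $u,v\in\cH_W$ such that, along a subsequence, the elements $\langle X_{n,W}u,v\rangle\in\End(U_n)$ stay away from zero.

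Let $\eta_n\in\End(U_n)$ be any unit vectors. By \eqref{eq kernel}, every subsequence of the scalar kernels $\langle X_n,\eta_n\rangle$ has a further subsequence that converges locally uniformly on all walls. By step 2, the limit is a multiple of the identity. Normalise $u$, and set $\xi_n:=\langle X_{n,W}u,u\rangle$. Because $\eta_n$ is arbitrary,
\[
\|\langle X_{n,W''}u',v'\rangle-\langle u',v'\rangle\xi_n\|_{\HS}\to0
\]
for all walls $W''$, and all $u',v'\in\cH_{W''}$ that are polynomial in some ball model. So $\xi_n$ stays away from zero, and equivariance implies that $U_n(g)\xi_nU_n(g)^{-1}-\xi_n\to0$ for all $g\in G$. If we take $\eta_n$ scalar, then the limit kernel is zero, because $\Tr_GX_n=0$. So the scalar part of $\xi_n$ tends to zero. This is impossible for expanding representations.
\end{proof}

Let $Z=\bigoplus_WZ_W$ be a closed, $G$-invariant subspace of $\cH\otimes U$, with projection $P_Z$. We write
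\[
z_e:=\frac{\Tr_G(E_eP_Z)}{\dim U}\in[0,b_e],\qquad c(Z):=\frac{\|[S,P_Z]\|_2^2}{8\dim U}.
\]

\begin{lemma}\label{lem local}
Let $U$ be expanding, and let $k:=\dim_G((\cL\otimes U)\cap Z)/\dim U$. There is a $C_1$, independent of $U$ and $Z$, such that
\begin{itemize}
\item[(a)] $k\leq\frac12\sum_ez_e-c(Z)$;
\item[(b)] $\sum_e|z_e-tb_e|\leq C_1c(Z)$ for some $t\in\{0,1\}$.
\end{itemize}
For every $f\in I$ and both $t\in\{0,1\}$, we have
\begin{itemize}
\item[(c)] $|z_f-tb_f|\leq\frac12\sum_{e\neq f}|z_e-tb_e|+17c(Z)$;
\item[(d)] $k-\frac12\sum_{e\neq f}z_e\leq t(z_f-\frac12b_f)+\frac1{64}\sum_{e\neq f}|z_e-tb_e|$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $P:=(1+S)/2$. By lemma \ref{lem S}, $\Tr_G(SP_Z)=0$. Part (a) follows by expanding the right hand side of $k\dim U\leq\Tr_G(PP_ZPP_Z)$.

For (b), apply proposition \ref{prop gap} to $P_Z-a$, with $a=\sum z_e/\sum b_e$. This bounds $a(1-a)$ by a multiple of $c(Z)$.

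For (c), we may assume that $t=0$, as $c(Z^\perp)=c(Z)$. From $E_fP_Z=E_fSP_ZS+E_fS[S,P_Z]$ and lemma \ref{lem choice}(3), we get $z_f\leq\frac1{32}\sum_ez_e+16c(Z)$. This implies (c).

For (d), write $E:=E_f$. Then $\|PEP\|=\|EPE\|\leq3/4$. So $1-E$ is bounded below on $\cL$. Since $(1-y)^{-1}\leq1+4y$ on $[0,3/4]$, the projection onto $(1-E)\cL$ is at most
\[
(1-E)(P+4PEP)(1-E)=(1-E)(P+SES)(1-E).
\]
Taking the trace against $P_Z$, we find that $k\leq(\frac12+\frac1{64})\sum_{e\neq f}z_e$. This is the case $t=0$. The same bound holds for $\cL^\perp$ and $Z^\perp$. The case $t=1$ follows from it, because
\[
k=\sum_e(z_e-\tfrac12b_e)+\dim_G((\cL^\perp\otimes U)\cap Z^\perp)/\dim U.\qedhere
\]
\end{proof}

\section{Expanding representations}\label{sec reps}

We fix a tile as in lemma \ref{lem choice}, with $R$ large enough for lemma \ref{lem IMS} below. Let $\Gamma_1<\Gamma_0$ be generated by $G$ and the reflections in the walls. It is the fundamental group of the orbifold $A$ with mirrored boundary. We need many representations of $\Gamma_1$ that are expanding, and in which reflections have nonzero trace. Let $n:=2m+2$ and $r_0:=\operatorname{diag}(-1,1,\dots,1)\in\GL_n$.

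\begin{proposition}\label{prop bending}
There are a prime $p>n$, an injective homomorphism $\rho\colon\Gamma_1\to\GL_n(\Z_p)$, and a choice of $\Sigma$ and $\kappa$, such that
\begin{enumerate}
\item $\det\rho$ is the orientation character, and reflections map to conjugates of $r_0$;
\item for all $k$, every irreducible representation $U$ of
\[
H_k:=\{g\in\GL_n(\Z/p^{2k});\ \det g=\pm1\}
\]
with $\tr U(r_0)\neq0$ is expanding for $G$.
\end{enumerate}
\end{proposition}
\begin{proof}
By local rigidity, we may assume that $\Gamma_0<\mathrm{O}(2m+1,1)$ has entries in a number field. We bend $\Gamma_1$ along the hypersurface in lemma \ref{lem choice}(2), as in \cite{JM}. The bending element acts as $a$ on the linear span of the mirror, and as $a^{1-n}$ on its normal line. We take $a\neq1$ rational and close to $1$. The resulting representation $\rho$ is faithful, because it is the holonomy of a convex projective structure \cite{Koszul}.

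The components of the complement of the hypersurface in $A$ have Zariski dense fundamental groups in $\SO_n$. So the Zariski closure of $\rho(G)$ contains $\SO_n$. It does not normalise this group, because the bending element does not. As $\mathfrak{so}_n$ is a maximal subalgebra of $\mathfrak{sl}_n$, this closure is $\SL_n$.

By strong approximation \cite{Weisfeiler}, for a large prime $p$ that splits completely in the number field, $\rho$ takes values in $\GL_n(\Z_p)$, and $\rho(G)$ is dense in $\SL_n(\Z_p)$. Part (1) holds by construction.

Theorem 1 in \cite{SG} states that if the Zariski closure of a finitely generated infinite subgroup of $\GL_{n'}(\Z[1/q])$ has a perfect identity component, then its Cayley graphs modulo prime powers coprime to $q$ are expanders. This applies to $\rho(G)$ after restriction of scalars. Indeed, its closure then projects onto each factor of a power of $\SL_n$, so it is semisimple. Hence $G$ has a uniform spectral gap in all unitary representations of the groups $\SL_n(\Z/p^{2k})$ without invariant vectors.

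If $\tr U(r_0)\neq0$, then $U$ stays irreducible on this subgroup of index two in $H_k$. So it has no nonzero invariant traceless endomorphisms, and (2) follows.
\end{proof}

\begin{lemma}\label{lem characters}
\begin{itemize}
\item[(a)] For $\gamma\neq1$ in $\Gamma_1$, we have $\sum_U\dim(U)|\tr U(\gamma)|=o(|H_k|)$, where $U$ runs over the irreducible representations of $H_k$.
\item[(b)] There are $\delta_0>0$ and negative numbers $\theta_k\to0$ such that the irreducible representations with $\tr U(r_0)=\theta_k\dim U$ make up a proportion at least $\delta_0$ of $\C[H_k]$.
\end{itemize}
\end{lemma}
\begin{proof}
By the Cauchy--Schwarz inequality and character orthogonality, the sum in (a) is at most $|H_k|$ divided by the square root of the size of the conjugacy class of $\gamma$. This size tends to infinity, as $\rho(\gamma)$ is not scalar.

For (b), we use the standard construction of regular characters, see \cite{Hill}. The kernel $J<H_k$ of reduction modulo $p^k$ is isomorphic to $\mathfrak{sl}_n(\Z/p^k)$. The trace form identifies its characters with traceless matrices $\xi$. At least a proportion $p^{-n^2}$ of these have $n$ distinct eigenvalues in $\mathbb{F}_p$. Such a $\xi$ is conjugate to a diagonal matrix, whose stabiliser is $TJ$, for the diagonal subgroup $T<H_k$.

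The group $TJ/\ker\xi$ is abelian. So the representation of $H_k$ induced from $\xi$ is the sum of the representations $U_\psi$ induced from the extensions $\psi$ of $\xi$ to $TJ$. These are irreducible by Clifford theory. A proportion $2^{-n}$ of the characters $\psi$ equal $\det$ on $\{\pm1\}^n$. Every involution in $TJ$ lies in $\{\pm1\}^nJ$, and $|J|$ is odd. So such a $\psi$ equals $-1$ on all conjugates of $r_0$ in $TJ$. Hence
\[
\frac{\tr U_\psi(r_0)}{\dim U_\psi}=\theta_k:=-\frac{\#\{g\in H_k;\ gr_0g^{-1}\in TJ\}}{|H_k|}<0.
\]
We take $\delta_0=2^{-n}p^{-n^2}$. Part (a) shows that $\theta_k\to0$.
\end{proof}

\section{A vanishing theorem}\label{sec vanishing}

\subsection{An orbifold with two mirrors}

Since $S$ is unitary, lemma \ref{lem choice}(3) implies that $|I|\geq64$. The free product of $|I|$ groups of order two has finite index in $\operatorname{PSL}_2(\Z)$. By Selberg's theorem \cite{Lubotzky}, it has finite quotients whose Cayley graphs have arbitrarily large girth, and Cheeger constant at least a fixed $h_0>0$. Let $\cG$ be such a graph, of girth greater than $4\ell+10$. The integer $\ell$ is chosen in the proof of theorem \ref{thm vanishing}. The edges of $\cG$ are labelled by $I$, and we write $b_e$ for the number attached to the label of an edge $e$. Fix edges $e_0$ and $e_1$ at distance greater than $\ell+1$.

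Take a copy of $A$ for each vertex. For every edge other than $e_0$, glue the two corresponding boundary components by the identity. We obtain a compact hyperbolic manifold $B$ with two totally geodesic boundary components. We call the endpoints of $e_0$ \emph{roots}.

Let $\Gamma<\Gamma_1$ be the fundamental group of the orbifold $B$ with mirrored boundary. Then $\Gamma=K\rtimes\Lambda$. Here $K$ is generated by the reflections, and $\Lambda=\pi_1(B)$ is the stabiliser of a chamber $\tilde B$ of $K$. This chamber is a tree of tiles.

Let $\phi\colon\Gamma\to\Lambda\to\Z$ be the intersection number with the wall $e_1$. The lifts of this wall cut the associated cyclic cover into copies of $B\setminus e_1$, which we call \emph{levels}. For $L\geq1$, let $\Gamma_L=K\rtimes\Lambda_L$ be the kernel of $\phi$ modulo $2L$. The cover $B_L:=\tilde B/\Lambda_L$ has levels indexed by $\Z/2L$, and each level contains two mirrors. A sequence $\sigma\in\{\pm1\}^{\Z/2L}$ defines a character of $\Gamma_L$ that is trivial on $\Lambda_L$, and equals $\sigma_j$ on reflections of level $j$.

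For a unitary representation $V$ of $\Gamma_L$, we write $C^*(V)$ for the complex of equivariant $V$-valued cochains on $\bH$.

\begin{theorem}\label{thm vanishing}
If $\ell$ is large enough, then there is a $c_0>0$ such that the following holds for all $k$ and $L$. Let $U$ be an irreducible representation of $H_k$ with $\theta:=\tr U(r_0)/\dim U\neq0$. Suppose that
\[
\sum_{j=1}^{2L}\sigma_j=0,\qquad\text{and}\qquad|\theta|\,|\sigma_1+\dots+\sigma_j|\leq c_0\quad\text{for all }j.
\]
Then the reduced cohomology of $C^*(U\otimes\sigma\otimes\ell^2(\Lambda_L))$ is zero.
\end{theorem}

\subsection{Reduction to the walls}

The complex in theorem \ref{thm vanishing} consists of the $U$-valued $\ell^2$-cochains on $\tilde B$ whose values on each mirror $W$ lie in
\[
U_W:=\{u\in U;\ \sigma(r_W)U(r_W)u=u\}.
\]
We cut $\tilde B$ into tiles $v$, and call the walls between them \emph{inner} walls. By the Mayer--Vietoris sequence and lemma \ref{lem tile cohomology}, only the Betti numbers in degrees $m$ and $m+1$ can be nonzero. They are the $\Lambda_L$-dimensions of the kernel $\cK$ and of the cokernel of
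\begin{equation}\label{eq MV}
\bigoplus_v\cL_v\otimes U\to\bigoplus_{W\text{ inner}}\cH_W\otimes U\ \oplus\bigoplus_{W\text{ mirror}}\cH_W\otimes(U/U_W).
\end{equation}
On an inner wall, this map takes the difference of the restrictions from the two sides. The dimensions of its source and target differ by $b_{e_0}\tr U(r_0)\sum_j\sigma_j=0$. So we have to prove that $\cK=0$.

An element $f\in\cK$ has a component $f_v$ on each tile, and a restriction $f_W$ to each wall. Let $\cK_v$ and $Z_W$ be the closures of the spaces of all $f_v$ and all $f_W$. Let $k_v$ and $z_e$ be their dimensions over their stabilisers, divided by $\dim U$. Here $v$ and $e$ run over the tiles and walls of $B_L$.

\begin{lemma}\label{lem excess}
We have $\dim_{\Lambda_L}\cK=\dim(U)\bigl(\sum_vk_v-\sum_{e\text{ \rm inner}}z_e\bigr)$.
\end{lemma}
\begin{proof}
The map \eqref{eq MV} restricts to a map $\bigoplus_v\cK_v\to\bigoplus_{W\text{ inner}}Z_W$ with kernel $\cK$. We show that its image is dense. Let $g$ be orthogonal to the image, and let $f\in\cK$. Then $W\mapsto\langle f_W,g_W\rangle$ is an absolutely summable flow on the tree of tiles, without divergence. Summing the divergence over the tiles on one side of $W$, we find that $\langle f_W,g_W\rangle=0$. This holds for all $f$, so $g_W=0$.
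\end{proof}

\subsection{Proof of theorem \ref{thm vanishing}}

Every tile is a translate of $\cA$ under $\Gamma_1$. So lemma \ref{lem local} applies to the spaces $Z_W$ on its walls, and $k_v$ is at most the number $k$ in that lemma. For a tile $v$ that is not a root, let $c_v$ be the number $c(Z)$, and let $t_v\in\{0,1\}$ be as in part (b). Let $c_{(j)}$ be the sum of the numbers $c_v$ on level $j$, and let $t_j$ be the most frequent value of $t_v$ there.

We first claim that there is a $C_2$, independent of $\ell$, such that
\begin{equation}\label{eq level}
\sum_e|z_e-t_jb_e|\leq C_2c_{(j)},
\end{equation}
where $e$ runs over the walls of the non-root tiles on level $j$. By part (b), the number $\nu$ of walls between two such tiles with different values of $t_v$ is at most a constant times $c_{(j)}$. Let $\nu'$ be the number of such tiles with $t_v\neq t_j$. By expansion, $h_0\nu'\leq\nu+2|I|+1$. A connected Cayley graph of valence at least $64$ stays connected after removing two vertices and an edge, see theorem 3.4.2 in \cite{GR}. So $\nu\geq1$ if $\nu'\geq1$, and $\nu'$ is at most a constant times $\nu$. Now \eqref{eq level} follows from part (b).

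Next, let $v$ be a root on level $j$. For its mirror $f$, we have $z_f\leq\frac12(1+\sigma_j\theta)b_{e_0}$. By part (d),
\[
k_v-\frac12\sum_{e\neq f}z_e\leq\frac12b_{e_0}\theta\sigma_jt_j+\frac1{64}\sum_{e\neq f}|z_e-t_jb_e|,
\]
where $e$ runs over the walls of $v$. The tiles within distance $\ell$ of the two roots form two disjoint trees on level $j$. We apply part (c) to these tiles, moving outward from the roots. This shows that the last terms, for the two roots together, are at most
\[
2^{-\ell}C_2c_{(j)}+\tfrac{17}{64}c_{(j)}.
\]
We choose $\ell$ so that this is at most $c_{(j)}/2$.

For the tiles that are not roots, we use part (a). By lemma \ref{lem excess},
\[
\frac{\dim_{\Lambda_L}\cK}{\dim U}\leq b_{e_0}\theta\sum_j\sigma_jt_j-\frac12\sum_jc_{(j)}.
\]
Summation by parts bounds the first term by $b_{e_0}c_0\sum_j|t_j-t_{j+1}|$. Applying \eqref{eq level} to the wall between levels $j$ and $j+1$, we get
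\[
b_{e_1}|t_j-t_{j+1}|\leq C_2(c_{(j)}+c_{(j+1)}).
\]
So $\cK=0$ if we take $c_0:=b_{e_1}/(4C_2b_{e_0})$.\qed

\subsection{A gap outside the middle degrees}

\begin{lemma}\label{lem IMS}
Suppose that $R$ is large enough, depending only on the triangulation. Let $p\neq m,m+1$. Then $\Box^p\geq2g_0$ on $C^*(V_0\otimes\ell^2(\Lambda_L))$, for all finite-dimensional unitary representations $V_0$ of $\Gamma_L$. The same holds for $\Delta^p$.
\end{lemma}
\begin{proof}
We are dealing with $K$-equivariant $V_0$-valued cochains or forms that are square-integrable modulo $K$. Choose functions $\chi_1$ and $\chi_2$ of the distance to the mirrors of $K$, with $\chi_1^2+\chi_2^2=1$ and gradients $O(1/R)$. We let $\chi_1$ vanish within distance $R/8$, and $\chi_2$ beyond distance $R/4$. Each component of the support of $\chi_1$ lies in one chamber, and each component of the support of $\chi_2$ is a neighbourhood of one mirror. On such a component, $\chi_if$ is square-integrable on $\bH$, so \eqref{eq spectrum} applies to it. The IMS localisation formula gives the lower bound $4g_0-O(1/R^2)$.
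\end{proof}

\section{The towers}\label{sec towers}

\subsection{Construction}

Let $M'$ be the quotient of $\bH$ by the orientation-preserving subgroup of $\Gamma$. This is a finite cover of $M$. For large $k$, let $L=L_k$ be the power of $4$ with
\begin{equation}\label{eq L}
c_0/8<|\theta_k|\sqrt L\leq c_0/4.
\end{equation}
We let $k$ run through a sequence along which $L_k$ increases strictly. Let $\Xi_L$ be the group of sequences $\sigma$ for which $\sigma_j\sigma_{j+L}$ is independent of $j$. Let $\Lambda'_k<\Lambda_L$ be decreasing normal subgroups of $\Lambda$. We consider two cases at once: these subgroups are all trivial, or they all have finite index. In the second case they are specified below. Set
\begin{equation}\label{eq V}
V_k:=\C[H_k]\otimes\Bigl(\bigoplus_{\sigma\in\Xi_L}\sigma\Bigr)\otimes\ell^2(\Lambda_L/\Lambda'_k),
\end{equation}
and let $\Pi_k<\Gamma_L$ be the kernel of this representation.

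The groups $\Xi_L$ are translation invariant, and increase with $k$. So the groups $\Pi_k$ are normal in $\Gamma$ and decreasing. By proposition \ref{prop bending}, they lie in $\pi_1(M')$ and have trivial intersection. Hence the manifolds $\bH/\Pi_k$ form a cofinal regular tower over $M'$. Its deck groups are residually finite, since $\Lambda_L$ is.

On complexes $C^*(V_0\otimes\ell^2(\Lambda_L/\Lambda'_k))$, we use the von Neumann trace of $\Lambda_L/\Lambda'_k$ divided by $2L\dim V_0$. We denote it by $\Tr$, and normalise dimensions and determinants accordingly. The normalised character of $V_k$ is the indicator function of $\Pi_k$. So $C^*(V_k)$ has the same normalised spectral measures as the cochain complex of $\bH/\Pi_k$.

Assign to each simplex, equivariantly, the level $X\in\Z$ of a tile containing it. On a mirror of $K$, this is the level of that mirror. Let $\|j\|$ be the distance from $j$ to $2L\Z$. For $x\geq0$, set
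\[
h:=x\|X\|,\qquad d^h:=e^{-h}de^h.
\]

\begin{lemma}\label{lem limit}
Let $V'_k\subset V_k$ be a sum of terms $U\otimes\sigma\otimes\ell^2(\Lambda_L/\Lambda'_k)$, of relative dimension bounded away from zero. Then on $C^*(V'_k)$, for small $x\geq0$,
\begin{itemize}
\item[(a)] $\limsup_k\log\Det d_m^h\leq\frac12(t(x)+t(-x))$;
\item[(b)] $\Tr(f(d_p^*d_p)[h,d_p^*]d_p)\to0$, for all $p$ and all continuous functions $f$.
\end{itemize}
\end{lemma}
\begin{proof}
By lemma \ref{lem characters}(a), the normalised character of $V'_k$ tends to zero uniformly on each nontrivial conjugacy class of $\Gamma$. Consider a polynomial in $d$, $d^h$, $[h,d]$ and their adjoints. Outside a bounded number of levels near $0$ and $L$, its matrix agrees with the one obtained by replacing $h$ by $xX$ or by $-xX$. So its trace tends to the average of the $\Gamma$-traces of these two operators. This proves (b).

The normalised Betti numbers tend to zero, because $D$ is injective on $\bH$. Hence $\dim\ker d_m^h=\dim\ker d_m$ tends to $\nu:=\dim_\Gamma\ker d_m$. For all $\varepsilon>0$, the upper limit in (a) is therefore at most the average over both signs of
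\[
\tfrac12\Tr_\Gamma\log(d_{m,\pm x}^*d_{m,\pm x}+\varepsilon^2)-\nu\log\varepsilon.
\]
For small $x$, the ranks of the operators $d_{p,x}$ with $p\neq m$ are constant. So these expressions tend to $t(\pm x)$ as $\varepsilon\to0$.
\end{proof}

\subsection{The combinatorial determinant}

We call $\sigma\in\Xi_L$ \emph{admissible} if $\sigma_{j+L}=-\sigma_j$ for all $j$, and
\[
\max_{j\leq L}|\sigma_1+\dots+\sigma_j|\leq2\sqrt L,\qquad\sum_{j=1}^{2L}\sigma_j\|j\|=\sum_{j=1}^L\sigma_j(2j-L)\leq-\frac{L^{3/2}}3.
\]
For independent signs $\sigma_1,\dots,\sigma_L$, the first inequality fails with probability at most $1/4$, by Kolmogorov's inequality. The sum in the second has variance asymptotic to $L^3/3$. By the central limit theorem, its absolute value exceeds $L^{3/2}/3$ with probability greater than $1/2$ for large $L$. So at least $1/16$ of $\Xi_L$ is admissible.

Write $V_k=V_k^+\oplus V_k^-$, where $V_k^+$ collects the terms with $\sigma$ admissible and $U$ as in lemma \ref{lem characters}(b). The relative dimension of $V_k^+$ lies between $\delta_0/16$ and $1/2$. By \eqref{eq L}, theorem \ref{thm vanishing} applies to all these $U$ and $\sigma$.

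Let $\varepsilon_k$ be the total normalised Betti number of $C^*(V_k^+)$, plus the dimensions of the spectral subspaces of $\Box^p$ for $[0,g_0]$, over all $p\neq m,m+1$. If $\Lambda'_k$ is trivial, then $\varepsilon_k=0$ by theorem \ref{thm vanishing} and lemma \ref{lem IMS}. In the case of finite index, let $\Lambda'_k$ run through a residual chain of $\Lambda$, with $k$ fixed. Then spectral measures converge weakly. Betti numbers converge by L\"uck approximation with algebraic coefficients \cite{DLMSY,Lueck94}. So we can choose the groups $\Lambda'_k$ inductively such that
\begin{equation}\label{eq deep}
L_k\varepsilon_k\to0.
\end{equation}

\begin{proposition}\label{prop loss}
In both cases, $\limsup_k\log\Det d_m<t(0)$ on $C^*(V_k)$.
\end{proposition}
\begin{proof}
We first work on $C^*(V_k^+)$, for a fixed small $x>0$. Let $P'_p$ and $P''_p$ be the projections onto the closures of the images of $d_p^*$ and $d_p$. Set
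\[
\Phi_p:=\Tr(hP'_p)-\Tr(hP''_p).
\]
By multiplicativity of the determinant and operator concavity of the logarithm,
\begin{equation}\label{eq Jensen}
\begin{split}
\log\Det d_m^h&=\log\Det d_m+\tfrac12\log\Det(P'_me^{2h}P'_m)+\tfrac12\log\Det(P''_me^{-2h}P''_m)\\
&\geq\log\Det d_m+\Phi_m.
\end{split}
\end{equation}

Let $p\neq m$, and $f(\lambda):=1/\max(\lambda,g_0)$. Up to errors of trace norm at most $\varepsilon_k$, we have $P'_p=d_p^*d_pf(d_p^*d_p)$ and $P''_p=d_pf(d_p^*d_p)d_p^*$. As $|h|\leq xL$, it follows from \eqref{eq deep} and lemma \ref{lem limit}(b) that
\[
\Phi_p=\Tr(f(d_p^*d_p)[h,d_p^*]d_p)+o(1)=o(1).
\]
By the Hodge decomposition and \eqref{eq deep}, we conclude that
\[
(-1)^m\Phi_m=\sum_p(-1)^p\Tr(h|_{C^p})+o(1).
\]

We compute the right hand side. The orbits of simplices of level $j$ correspond to the simplices of $B$. For a term of $V_k^+$ with signs $\sigma$, the relative dimension of the space of values is $1$ on an interior simplex, and $(1+\sigma_j\theta_k)/2$ on a boundary simplex. The alternating sum of these dimensions is
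\[
\chi(B)-\tfrac12\chi(\partial B)+\tfrac12\sigma_j\theta_k\chi(\partial B)=(-1)^mb_{e_0}\theta_k\sigma_j,
\]
in accordance with \eqref{eq index}. So $\Phi_m$ is, up to $o(1)$, an average over admissible $\sigma$ of
\[
\frac{b_{e_0}\theta_kx}{2L}\sum_{j=1}^{2L}\sigma_j\|j\|\geq\frac{b_{e_0}|\theta_k|\sqrt L}{6}\,x\geq c_1x,\qquad c_1:=\frac{b_{e_0}c_0}{48}.
\]

By \eqref{eq Jensen} and lemma \ref{lem limit}(a),
\[
\limsup_k\log\Det d_m\leq\tfrac12(t(x)+t(-x))-c_1x\qquad\text{on }C^*(V_k^+).
\]
By proposition \ref{prop corner}, we can fix $x$ so that this is at most $t(0)-c_1x/2$. On $C^*(V_k^-)$, the upper limit is at most $t(0)$, by lemma \ref{lem limit}(a) with $x=0$. So on $C^*(V_k)$ it is at most $t(0)-\delta_0c_1x/32$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proposition}\label{prop analytic}
In both cases, $\limsup_k\ell_m(\bH/\Pi_k)<\ell_m(\bH)$.
\end{proposition}
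\begin{proof}
Let $F_k(\lambda)$ be the normalised dimension of the spectral subspace of $|d_m|$ for $(0,\lambda]$, on $\bH/\Pi_k$. For all $\varepsilon>0$,
\[
\log\Det d_m=\int_{(0,\infty)}\log\max(\lambda,\varepsilon)\,dF_k(\lambda)-\int_0^\varepsilon F_k(\lambda)\,\frac{d\lambda}\lambda.
\]
Spectral measures and dimensions of kernels converge, so the first term tends to a number that is at least $t(0)$. By proposition \ref{prop loss}, there is a $c>0$ such that
\begin{equation}\label{eq small}
\liminf_k\int_0^\varepsilon F_k(\lambda)\,\frac{d\lambda}\lambda\geq c\qquad\text{for all }\varepsilon>0.
\end{equation}

Let $F_k^{\mathrm{an}}$ be the analogous function for the exterior derivative on $m$-forms. It is the same for the $L^2$-norm and for our Sobolev norm. The chain maps $\cW$ and $\cI$ are bounded uniformly on all covers, and $\cI\cW=1$. So $\cW$ is uniformly bounded below as a map from cochains modulo cocycles to forms modulo closed forms. By the min-max principle, $F_k(\lambda)\leq F_k^{\mathrm{an}}(C\lambda)$. Hence \eqref{eq small} holds for $F_k^{\mathrm{an}}$ as well.

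For $\lambda\leq t_0^{-1/2}$, we have $\int_{t_0}^\infty t^{-1}e^{-t\lambda^2}\,dt\geq\frac2e\log(t_0^{-1/2}/\lambda)$. So there is a $c'>0$ such that on $\bH/\Pi_k$,
\[
\liminf_k\int_{t_0}^\infty t^{-1}\vartheta_m(t)\,dt\geq c'\qquad\text{for all }t_0.
\]
In \eqref{eq ell}, we may split the integrals at $t_0$ instead of $1$. The first term then converges to its value on $\bH$, in every degree. Indeed, the normalised Betti numbers tend to zero, and the heat traces differ from those of $\bH$ by a sum over $\Pi_k\setminus\{1\}$ of terms with Gaussian bounds, while the injectivity radii tend to infinity. Letting $t_0\to\infty$, we find that $\limsup_k\ell_m(\bH/\Pi_k)\leq\ell_m(\bH)-c'$.
\end{proof}

Theorem \ref{thm A} is the finite index case of proposition \ref{prop analytic}.

\begin{proof}[Proof of theorem \ref{thm B}]
By Hodge duality, degrees $m$ and $m+1$ together contribute $\frac12(-1)^{m+1}\ell_m$ to $\tau$. So it is enough to show that $\ell_p(\bH/\Pi_k)\to\ell_p(\bH)$ in the other degrees. By the last paragraph of the previous proof, this follows if $\vartheta_p(t)=O(t^{-1/2})$ for $t\geq1$, uniformly in $k$.

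For part (b), we take the groups $\Lambda'_k$ trivial. Then lemma \ref{lem IMS} gives uniform exponential decay.

For part (a), the other degrees are $0$ and $3$, so we only need to consider functions. A finite connected cover of $M'$ of volume at least $s\geq1$ can be divided into connected pieces of volume comparable to $s$, with first nonzero Neumann eigenvalue at least a constant times $s^{-2}$. So the number of nonzero eigenvalues up to $\lambda^2\leq1$, per unit volume, is $O(\lambda)$ uniformly over all finite covers. This gives the required decay.
\end{proof}

\end{document}
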